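# Universal exponents for bootstrap percolation and kinetically constrained models of maximal resistance

Claude

*Autonomous unpublished manuscript*

**Abstract.** In two dimensions, the low-density behaviour of a critical bootstrap percolation model and of its kinetically constrained counterpart (KCM) is governed by one integer, the difficulty. In dimension $d\ge3$ the critical length is a tower of $r-1$ exponentials, where $r\in\{2,\dots,d\}$ is the resistance of the model. The power of the density at the top of the tower is uncomputable when $r<d$. Balister, Bollobás, Morris and Smith asked for its value in the remaining class, $r=d$. We solve this problem in every dimension, for bootstrap percolation and KCM at once. We define a computable integer $\alpha$ and prove that the critical length, the bootstrap infection time, and the mean infection and relaxation times of the KCM all equal $\exp_{(d-1)}(q^{-\alpha+o(1)})$, with polylogarithmic errors at the top of the tower. In particular the energy barriers, which can double the exponent of a planar KCM, do not affect it for these models.

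## 1. Introduction

The universality theory of bootstrap percolation aims to read the behaviour of a monotone cellular automaton off its local rule. The rule is given by an *update family* $\mathcal U$, a finite collection of finite non-empty subsets of $\mathbb Z^d\setminus\{0\}$ called *rules*. Starting from a set $A$ of infected sites, each step infects every $x$ such that $x+X$ is infected for some $X\in\mathcal U$. We write $[A]$ for the set of eventually infected sites and call $A$ *closed* if $[A]=A$.

Let $A$ contain each site independently with probability $q$. Two scales describe the process as $q\to0$. One is the median $T_c$ of the infection time of the origin. The other is the critical length $L_c=\min\{n:q_c(n)\le q\}$, where $q_c(n)$ is the least density at which the torus $\mathbb Z_n^d$ becomes fully infected with probability at least $1/2$.

The same family defines a *kinetically constrained model* on $\{0,1\}^{\mathbb Z^d}$, a model for the liquid/glass transition. Sites in state $0$ are called empty or infected. Let $c_x$ be the indicator that $x+X$ is empty for some rule $X$. At rate $c_x$ the site $x$ is resampled, and it becomes empty with probability $q$. The process is reversible for the corresponding product measure $\mu$. Its relaxation time $T_{\rm rel}$ is the best constant in the Poincaré inequality
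$$\operatorname{Var}(f)\le T_{\rm rel}\sum_x\mu\big(c_x\operatorname{Var}_x(f)\big),\qquad f\text{ local}.$$
Let $\tau_0$ be the first time the origin is empty in the stationary process. By [MT, Section 4], for small $q$,
$$c\,T_c\le \mathbb E_\mu(\tau_0)\le T_{\rm rel}/q .\tag{1.1}$$

Martinelli and Toninelli [MT] began the programme of finding the scaling of these times for general $\mathcal U$ and comparing it with that of $L_c$. In the plane the exponents are now known. Call a direction $u$ *stable* if no rule lies in $\{x:\langle x,u\rangle<0\}$. A critical planar family has an integer difficulty $\alpha$, and $\log L_c=q^{-\alpha+o(1)}$ [BSU, BDMS]. For the KCM the exponent is $\alpha$ if there are finitely many stable directions, and $2\alpha$ otherwise, because of energy barriers [MMT, HMT1, HMT2].

Less is known for $d\ge3$. Call $\mathcal U$ *subcritical* if every open hemisphere contains a non-empty open set of stable directions. Write $\exp_{(k)}$ and $\log_{(k)}$ for the $k$-fold iterates.

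**Theorem 1** ([BBMS1, BBMS2]). *A family which is not subcritical has a resistance $r\in\{1,\dots,d\}$, determined by its stable directions, and $q_c(n)=(\log_{(r-1)}n)^{-\Theta(1)}$.*

For $r<d$ the exponent hidden in $\Theta(1)$ is uncomputable [BBMS3]. Thus the families of *maximal resistance* $r=d$ form the only class for which a general effective formula can exist. They are the analogue of the critical planar families, and they include the $d$-neighbour model. The general bounds for this class are
$$q^{-1/(d-1)+o(1)}\le\log_{(d-1)}L_c\le q^{-C}.$$
Finding the exponent is posed as an open problem in [BBMS1, Section 1], where it is expected to be computable. It was known for particular families, such as the $d$-neighbour model [CC, CM, BBDM] and some anisotropic models [vEF]. For the KCM, a matching tower height is conjectured in [BBMS1, BBMS2], and [MT] treats the Fredrickson–Andersen models.

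### 1.1. Main results and plan of the paper

In Definition 4.1 we attach to every family a *difficulty* $\alpha(\mathcal U)$. It is a nested min-max, over $d-1$ successive hemispheres, of the number of infected sites needed to add a line to a stepped surface.

**Theorem 2.** *Let $d\ge3$ and let $\mathcal U$ not be subcritical. Then $\alpha=\alpha(\mathcal U)$ is a finite integer, computable from $\mathcal U$, and $\alpha\ge1$ if and only if $r=d$. In that case there are $c,C>0$ such that, for all small $q$ and each $T\in\{L_c,\,T_c,\,\mathbb E_\mu(\tau_0),\,T_{\rm rel}\}$,*
$$\frac{c\,q^{-\alpha}}{\log^{2d}(1/q)}\;\le\;\log_{(d-1)}T\;\le\;C\,q^{-\alpha}\log^2(1/q).$$

The upper bound is attained, up to the constant, by some of the three-dimensional models of [vEF]. We do not determine the power of the logarithm for each family, and the power $2d$ is surely not optimal.

Section 2 turns bootstrap percolation in a long thin region into a Poincaré inequality. It combines the constrained Poincaré inequality of [MT] with a bisection of paths, in the spirit of [Ben, AD, Har].

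Section 3 gives a general growth mechanism. Growing a polytope face by face goes back to [Sch], and was carried out for general families in [BBMS1] using the quasi-stable directions of [BSU]. Here we take the polytope to be the zonotope generated by the rules, which makes the geometry short.

Section 4 defines $\alpha$ and states the two bounds behind Theorem 2. Section 5 proves them. The lower bound borrows trees of stable directions and the idea of icebergs from [BDMS, BBMS2], and flexible barriers from [BBPS]. Its main new ingredients are a way of burying rare defects under concave unions of half-spaces, and barriers which are rigid in only one direction. The latter produce the sharp exponent. From [BBMS1, BBMS2] we use only Theorem 1, to identify the class $\alpha\ge1$. Computability is proved in the appendix.

## 2. A Poincaré inequality from bootstrap percolation in a thin region

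**Notation.** Distances are Euclidean, and $B(E,s)$ is the closed $s$-neighbourhood of a point or set $E$. The integer $\varrho$ bounds the norm of every vector in a rule. Constants $c,C$ do not depend on $q$ and may change from line to line, and $q$ is always small. A subset of $\mathbb R^d$ is infected if all its lattice sites are. The process *restricted to* $\Delta$ ignores all sites outside $\Delta$.

Throughout this section $\Delta\ni0$ is a finite set of sites with
$$\langle z,u\rangle<0\quad\text{for all }z\in\Delta\setminus\{0\},\tag{2.1}$$
for some $u\in\mathbb Z^d\setminus\{0\}$.

**Theorem 2.1** ([MT, Theorem 2], translation invariant case). *Let $\hat c_x$ be the indicator of the translate by $x$ of an event which depends only on $\Delta\setminus\{0\}$ and fails with probability $\varepsilon<1/(4|\Delta|)$. Then $\operatorname{Var}(f)\le4\sum_x\mu(\hat c_x\operatorname{Var}_x(f))$ for all local $f$.*

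**Proposition 2.2.** *Suppose that, for some $w\ne0$, each slab $\{s\le\langle z,w\rangle<s+\varrho|w|\}$ contains at most $V$ sites of $\Delta$. Suppose also that the bootstrap process restricted to $\Delta$ infects the origin with probability at least $1-1/(10|\Delta|)$. Then*
$$\log T_{\rm rel}\le CV\log^2(|\Delta|/q).$$

A path of configurations is *legal* if each step flips one site whose constraint is satisfied. A legal path stays legal when it is reversed. It also stays legal when one site is kept empty throughout and its flips are omitted. Cut $\Delta$ into slabs as above and discard those containing no site.

**Lemma 2.3.** *Let $I$ be a union of fewer than $2^k$ consecutive slabs. Suppose that $y\in I$ is infected by the bootstrap process which starts from the empty sites of $\omega$ and updates only sites of $I$. Then a legal path of length at most $(CV)^k$ leads from $\omega$ to $\omega$ with $y$ emptied. Every configuration on it is obtained from $\omega$ by emptying at most $CVk$ sites of $I$.*

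*Proof.* We use induction on $k$. The middle slab splits the rest of $I$ into two halves at distance more than $\varrho$. Let $b_1,\dots,b_m$ be the occupied sites of the middle slab which are infected no later than $y$, in order of infection.

Suppose $b_1,\dots,b_{i-1}$ have been emptied. A site in either half which is infected before $b_i$ is then infected by the process updating that half only. By induction we can therefore empty, one after another, the sites of the rule that infects $b_i$. Flip $b_i$ and retrace these paths.

After $b_m$, if $y$ lies in one of the halves, empty it by the induction hypothesis. Finally retrace the whole path with $y$ kept empty. Passing from $k-1$ to $k$ multiplies the length by at most $CV$ and adds at most $CV$ emptied sites. ∎

*Proof of Proposition 2.2.* Let $\hat c_0$ indicate that the restricted process infects the origin when the origin starts healthy. It fails with probability at most $1/(5|\Delta|)$, so Theorem 2.1 applies.

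If $\hat c_x(\omega)=1$ and $\omega_x=1$, Lemma 2.3 gives a legal path which empties $x$, with $k\le C\log(2|\Delta|)$. Erase its loops and put $S=CVk$. A given configuration $\omega'$ lies on the paths of at most $(|\Delta|+1)^S$ configurations $\omega$, and each of them satisfies $\mu(\omega)/\mu(\omega')\le q^{-S}$. By Cauchy–Schwarz,
$$\mu(\hat c_x\operatorname{Var}_xf)\le \frac{(CV)^k(|\Delta|+1)^Sq^{-S}}{q(1-q)}\sum_{z\in x+\Delta}\mu(c_z\operatorname{Var}_zf).$$
Summing over $x$ concludes the proof. ∎

## 3. A general approach to the growth of droplets

**Induced families.** Let $\mathcal V$ be a family of rules on a lattice $\Lambda$ of rank $j\ge0$. We now allow the empty rule, which infects every site. For a direction $u$, the *induced family* is
$$\mathcal V_u=\{X\cap u^\perp:\ X\in\mathcal V,\ \langle x,u\rangle\le0\text{ for all }x\in X\}.$$
Call $u$ *generic* if it is orthogonal to no vector of a rule. We say that $\mathcal V$ is *soft* if, for every generic $u$, some rule lies in $\{\langle\cdot,u\rangle<0\}$. It is *$w$-soft* if this holds for every generic $u$ with $\langle u,w\rangle>0$. Considering the directions $u+\varepsilon u'$ gives two facts.

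* If $\mathcal V$ is soft, so is every $\mathcal V_u$.
* If $\mathcal V$ is $w$-soft, then $\mathcal V_u$ is soft when $\langle u,w\rangle>0$, and $w$-soft when $\langle u,w\rangle=0$.

A *frame* is a finite spanning set $\mathcal X\subset\Lambda\setminus\{0\}$ containing all rules. Its *cells* are the classes of non-zero directions on which the signs of $\langle x,\cdot\rangle$, $x\in\mathcal X$, are constant. The induced family depends only on the cell $\sigma$. We regard it as a family $\mathcal V_\sigma$ on $\Lambda\cap\sigma^\perp$, with frame $\mathcal X\cap\sigma^\perp$.

**Droplets and tubes.** Let $\Pi=\sum_{x\in\mathcal X}(-1,1)\,x$, an open zonotope. A *droplet* of size $R\ge1$ is a set $y+R\Pi$ with $y$ real. Given $w\in\mathcal X$, a *tube* of size $R$ is a set
$$Q_R[s,s']=y+R\Pi+[s,s']\,w .$$

Faces are taken relatively open, and they are indexed by the cells of outer normals. The face $\sigma$ of a droplet is a droplet of the same size for $\mathcal V_\sigma$. The face $\sigma$ of a tube is *lateral* if $\sigma\perp w$, and it is then a tube for $\mathcal V_\sigma$. It is a *front face* if every facet whose closure contains it has outer normal $u$ with $\langle u,w\rangle>0$. A front face is a droplet for $\mathcal V_\sigma$.

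**Lemma 3.1.** *Let $F$ be the face $\sigma$ of a droplet or tube $Q$. Suppose that $Q$, and all other faces whose closure contains $F$, are infected. Then every step of the $\mathcal V_\sigma$-process restricted to $F$ is a step of the $\mathcal V$-process.*

*Proof.* Write $Q=y'+\sum_x(-R_x,R_x)x$ with all $R_x\ge1$. A point of $F$ has the form $z=y'+\sum_xt_xx$, where $|t_x|<R_x$ for $x\perp\sigma$, and $t_x=R_x\operatorname{sgn}\langle x,\sigma\rangle$ otherwise.

If $\langle x,\sigma\rangle<0$, then $z+x$ is obtained by replacing $t_x=-R_x$ by $1-R_x\in(-R_x,R_x)$. So $z+x\in\overline Q\setminus F$, and every hyperplane supporting $\overline Q$ at $z+x$ contains $F$. Hence $z+x$ is infected by assumption. ∎

We will enlarge $Q$ in two ways. The first is to dilate a droplet about an interior point, and then all faces are called *moving*. The second is to increase $s'$ in a tube, and then the front faces are the moving ones.

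The sites gained at a given instant lie on moving faces. Normals are rational, so there are at most $C$ such instants per unit increase of the size or of $s'$. Applying Lemma 3.1 in order of decreasing dimension, we obtain:

**(S)** *The infection follows the enlargement provided that, at each of these instants, every moving face is filled by its own restricted process.*

**Definition 3.2.** Let $\ell,M\ge1$, possibly depending on $q$. Below, $\gamma\in(0,1]$ and $C$ are constants.

* $\mathcal V$ *fills at scale $\ell$* if every droplet of size $R$ is entirely infected by the process restricted to it, except with probability $3\exp(-(R/\ell)^\gamma)$.
* $\mathcal V$ *spreads at scales $(\ell,M)$* if, for all $y$, $R$ and $L\ge MR^C$, the process restricted to $Q_R[0,L]$ infects $Q_R[MR^C,L]$, except with probability $CL\exp(-(R/\ell)^\gamma)$.

Fix a constant $R_1\ge\varrho$. For now $R_1=\varrho$ would do, but a larger value is needed in Section 5.1.

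**Lemma 3.3.** *Let $j\ge1$. Suppose that the families of the front faces fill at scale $\ell$, and that those of the lateral faces spread at scales $(\ell,M')$, all with exponent $\gamma$. Then $\mathcal V$ spreads at scales $(\ell,M)$ with exponent $\gamma$, where*
$$\log M=\log M'+C\big(\ell\log^{1/\gamma}(2\ell M')\big)^{j-1}\log(1/q).$$

*Proof.* All tubes below have the same axis.

*Advancing.* By (S), if $Q_R[s,s]$ is infected then so is $Q_R[s,s+L]$, except with probability $C(L+1)\exp(-(R/\ell)^\gamma)$.

*Widening.* Suppose that $Q_R[s,s+L']$ is infected, where $L'=CM'R^C$ with $C$ large. By Lemma 3.1 and the hypothesis, its lateral facets become infected, apart from an initial stretch of length $M'R^{C'}$, where $C'$ is the constant of Definition 3.2 for these faces. Discard this stretch of the tube and repeat with the lateral faces of the next dimension, and so on.

Except with probability $CL'\exp(-(R/\ell)^\gamma)$, this infects a long segment of the closed cylinder $y+R\overline\Pi+\mathbb Rw$. The segment contains all sites of a droplet of size $R'$ on the same axis, provided that $R'\le R+1$ and that no lateral hyperplane meets the lattice at a size strictly between $R$ and $R'$. So a bounded number of rounds of advancing and widening increases the size by one.

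*One attempt.* Put $R_*=C\ell\log^{1/\gamma}(2\ell M')$. The failure probabilities of all rounds at sizes at least $R_*$ sum to at most $1/2$.

These rounds only use those sites of the initial droplet $Q_{R_*}[s,s]$ which lie within $R_1$ of its boundary. There are at most $CR_*^{j-1}$ of them. Requiring them to be in $A$ and using Harris' inequality, we get a droplet of any prescribed size $R\ge R_*$ with probability at least $p=\frac12q^{CR_*^{j-1}}$. The attempt uses a segment of length $CM'R^C$.

*Many attempts.* Make $\lceil R/p\rceil$ attempts in segments with disjoint $R_1$-neighbourhoods. They fit in $Q_R[0,MR^C]$, and they all fail with probability at most $e^{-R}$. A successful droplet then advances to position $L$. This proves the claim for $R\ge R_*$. For $R<R_*$ the asserted bound exceeds one, because $L\ge M$. ∎

**Lemma 3.4.** *Suppose that the families of all faces of $\Pi$ fill at scale $\ell'$, and that $\mathcal V$ spreads at scales $(\ell,M)$, possibly for a different frame. Then $\mathcal V$ fills at scale $(2\ell\ell'M)^C$.*

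*Proof.* It suffices to consider a droplet $Q$ of size $R\ge(2\ell\ell'M)^C$. Put $R'=R^{c}$ with $c$ small. The concentric droplet of half the size contains $\lceil R'\rceil$ tubes of size $R'$ and length $MR'^{C'}$, with disjoint $R_1$-neighbourhoods. Independently, with probability at least $1/2$, each tube infects a prescribed droplet of size $cR'$ for the frame of $Q$.

Any one of these droplets can be dilated to $Q$. By (S), the infection follows except with probability $CR\exp(-(cR'/\ell')^\gamma)$. The total failure probability is at most $\exp(-R^{c'})$. ∎

Put $\theta_0=1$ and $\theta_j=\exp_{(j-1)}(q^{-C_j})$, with $C_j$ large.

**Corollary 3.5.** *A soft family of rank $j$ fills at scale $\theta_j$. A $w$-soft family of rank $j\ge1$ spreads at scales $(\theta_{j-1},\theta_j)$, with $\gamma=1$ when $j=1$.*

*Proof.* A soft family of rank $0$ contains the empty rule. For $j\ge1$, use induction, applying first Lemma 3.3 and then Lemma 3.4. When $j=1$ there are no lateral faces, and we take $\ell=M'=\gamma=1$. ∎

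## 4. The difficulty of an update family

**Flags.** A *flag* is a sequence $f=(u_1,\dots,u_k)$ of mutually orthogonal non-zero vectors of $\mathbb Z^d$, of length $|f|=k\le d-1$. Let $\operatorname{sgn}_f(x)$ be the sign of the first non-zero term among $\langle x,u_1\rangle,\dots,\langle x,u_k\rangle$, and $0$ if $x\in f^\perp$. Put
$$W_f=\{x\in\mathbb Z^d:\operatorname{sgn}_f(x)<0\}.$$
One may picture a flat surface carrying an incomplete layer, whose edge carries an incomplete row, and so on.

We say that $x$ is *below* $y$ for $f$ if $x-y\in W_f$. When $W_f$ is infected, the sites of $f^\perp$ obey the family
$$\mathcal U_f=\{X\cap f^\perp:X\in\mathcal U,\ X\subset W_f\cup f^\perp\}.$$
Note that $\mathcal U_{(f,u)}=(\mathcal U_f)_u$. A flag of length $d-1$ is a *leaf*. For a leaf, $\mathbb L_f=\mathbb Z^d\cap f^\perp$ is a line.

**Definition 4.1.** A finite set $Z$ is a *helping set* for a leaf $f$ if, for some $s$, the process restricted to $B(\mathbb L_f,s)$ and started from $W_f\cup Z$ infects infinitely many sites of $\mathbb L_f$. Let $\alpha(f)\in\{0,1,\dots,\infty\}$ be the least size of a helping set. For a shorter flag put
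$$\alpha(f)=\min_{w\in f^\perp\setminus\{0\}}\ \sup\big\{\alpha(f,u):\ u\in\mathbb Z^d\cap f^\perp,\ \langle u,w\rangle>0\big\}.$$
The *difficulty* $\alpha(\mathcal U)$ is the value at the empty flag.

The next lemma extends a periodicity argument of [BDMS].

**Lemma 4.2.** *If $Z$ is a helping set for $f$, there are a finite set $S$ meeting $\mathbb L_f$ and a vector $e\in\mathbb L_f\setminus\{0\}$ such that $S\subset[W_f\cup Z]$ and $S+e\subset[W_f\cup S]$.*

*Proof.* Let $Y$ be the set of sites outside $W_f$ infected by the restricted process. Cut $B(\mathbb L_f,s)$ into successive translates $T_n$ along the line, so long that a rule only sees adjacent ones. Number them so that $Y\cap\mathbb L_f$ meets $T_n$ for arbitrarily large $n$.

For large $n$, the part of $Y$ beyond $T_n$ is exactly what $W_f\cup(Y\cap T_n)$ infects there. Choose large $n<n'$ such that $Y\cap T_{n'}=(Y\cap T_n)+e$, where $T_{n'}=T_n+e$. Then $Y$ is $e$-periodic from $T_n$ on, and $S=Y\cap(T_n\cup\dots\cup T_{n'})$ has the required properties. ∎

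**Lemma 4.3.**

(a) *If $\mathcal U_f$ is soft then $\alpha(f)\le\varrho$. If moreover its rules do not span $f^\perp$, then $\alpha(f)=0$.*

(b) *If $\mathcal U_f$ has no rule then $\alpha(f)=\infty$.*

(c) *If $|f|\le d-2$ and $\alpha(f)<\infty$, there is a non-zero integer vector $w_f\in f^\perp$ such that $\mathcal U_f$ is $w_f$-soft and $\alpha(f,u)\le\alpha(f)$ whenever $\langle u,w_f\rangle>0$.*

(d) *If $\mathcal U$ is not subcritical then $\alpha(\mathcal U)<\infty$.*

*Proof.* (a) For a soft leaf, $\varrho$ consecutive sites infect the whole line. The first claim follows by downward induction on $|f|$.

For the second claim, a soft family whose rules contain no vector has the empty rule, and then $\alpha(f)=0$. This covers the leaves. Otherwise let $w$ be a vector of a rule of $\mathcal U_f$. If $\langle u,w\rangle>0$, the rules of $\mathcal U_{(f,u)}$ do not span $(f,u)^\perp$, so $\alpha(f,u)=0$ by induction.

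(b) It suffices to treat leaves. Given a helping set, take the highest line parallel to $\mathbb L_f$ on which the restricted process infects infinitely many sites. A far-away site of this line is infected without using higher lines. The rule it uses lies in $W_f\cup f^\perp$, so $\mathcal U_f$ has a rule.

(c) Let $w$ attain the minimum, and fix a frame for $\mathcal U_f$. Let $\mathcal K$ be the union of two kinds of sets: the closures of the open cells $\sigma$ with $(\mathcal U_f)_\sigma=\emptyset$, and the one-dimensional cells $\mathbb R_+u$ with $\alpha(f,u)>\alpha(f)$. By (b), $\langle\cdot,w\rangle\le0$ on $\mathcal K$. As $\mathcal K$ is a finite union of rational polyhedral cones, some integer vector $w_f\neq0$ has the same property.

Then $\mathcal U_f$ is $w_f$-soft. Let $\langle u,w_f\rangle>0$. If $u$ spans a one-dimensional cell, then $\alpha(f,u)\le\alpha(f)$ by the choice of $\mathcal K$. Otherwise the rules of $\mathcal U_{(f,u)}$ do not span $(f,u)^\perp$, and (a) gives $\alpha(f,u)=0$.

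(d) Such a family is $w$-soft for some $w$, so (a) applies to all $u$ with $\langle u,w\rangle>0$. ∎

### 4.1. Main result

**Theorem 4.4.** *Let $d\ge3$ and $a=\alpha(\mathcal U)<\infty$.*

(i) *Both $L_c$ and $T_{\rm rel}$ are at most $\exp_{(d-1)}\big(Cq^{-a}\log^2(1/q)\big)$.*

(ii) *If $a\ge1$, both $L_c$ and $T_c$ are at least $\exp_{(d-1)}\big(cq^{-a}\log^{-2d}(1/q)\big)$.*

The bounds of Theorem 2 follow from this and (1.1). If $a=0$, then (i) is incompatible with Theorem 1 for $r=d$. If $a\ge1$, then (ii) is incompatible with Theorem 1 for $r<d$. Together with Lemma 4.3(d) and the appendix, this proves Theorem 2.

## 5. Proof of Theorem 4.4

**Reader's guide.** Part I nests the mechanism of Section 3. A droplet moves because lower-dimensional droplets nucleate on its front facets, and so on down to the lines, where helping sets are used. Each level costs one exponential. Part II shows that no level can be skipped, by constructing closed sets around the infection one scale at a time.

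### 5.1. Part I: the upper bound

Build a finite tree of flags, starting from the empty flag. For each flag $f$ in it with $|f|\le d-2$, fix $w_f$ as in Lemma 4.3(c) and a frame of $\mathcal U_f$ containing $w_f$. The children of $f$ are the flags $(f,u)$, where $u$ is the outer normal of a front facet of the corresponding tubes. Every flag in the tree has $\alpha(f)\le a$, and $\mathcal U_f$ is soft except possibly at the root.

For each leaf fix a helping set $Z$ with $|Z|\le a$, together with $S$ and $e$ from Lemma 4.2. Take $R_1\ge\varrho$ so large that the two inclusions of that lemma can be derived inside $B(0,R_1)$.

Let $F$ be a droplet for $\mathcal U_f$ in $y+f^\perp$, with $y\in\mathbb Z^d$. Let $\hat F\subset\mathbb R^d$ be the $R_1$-neighbourhood of the concentric droplet of half the size. We say that $F$ is *filled with help* if it is infected by the following two steps.

1. Run the $\mathcal U$-process restricted to $\hat F$, starting from $A\cup(y+W_f)$.
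2. Continue with the $\mathcal U_f$-process restricted to $F$.

*Spreading with help* is defined as in Definition 3.2, using the $\mathcal U$-process restricted to the $R_1$-neighbourhood of the tube and started from $A\cup(y+W_f)$. Put
$$\ell_1=Cq^{-a},\qquad \ell_j=\exp_{(j-1)}\big(C_jq^{-a}\log^2(1/q)\big)\quad(j\ge2).$$

**Proposition 5.1.** *Let $f$ be in the tree and let $j=d-|f|$.*

* *If $j\ge2$, then $\mathcal U_f$ spreads with help at scales $(\ell_{j-1},M_j)$, where $\log M_2\le Cq^{-a}\log^2(1/q)$ and $\log M_j\le\ell_{j-1}^C$ for $j\ge3$.*
* *If $j<d$, then for any fixed frame $\mathcal U_f$ fills with help at scale $\ell_j$, with $\gamma=1$ when $j=1$.*

*Proof.* Let $j=1$, so that $F$ is a segment, of size $R\ge C$ without loss of generality. Suppose that $Z+z\subset A$ for a site $z$ of its line. Then $z+S+ke$ is infected for each $k\ge0$, using only sites within $R_1$ of the segment from $z$ to $z+ke$.

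Orient the half-size segment along $e$. Except with probability $C\exp(-cRq^a)$, its first third contains such a $z$ in every residue class modulo $e$. Then $\varrho$ consecutive sites of its last third are infected, and softness fills $F$.

Now let $j\ge2$. We repeat the proof of Lemma 3.3, filling the front facets with help. This is legitimate for the following reasons. Let $F\subset y'+(f,u)^\perp$ be a front facet of size at least $C$. Every site of $\hat F\cap(y'+W_{(f,u)})$ lies in $y+W_f$ or in the tube behind $F$, so it is already infected. Also, being filled with help is an increasing event which depends only on sites within $R_1$ of $F$.

For the other faces we use Corollary 3.5. The remaining front faces fill at scale $\theta_{j-2}\le\ell_{j-1}$, and the lateral faces spread at scales $(\theta_{j-2},\theta_{j-1})$. So the conclusion of Lemma 3.3 holds with $\ell=\ell_{j-1}$ and $M'=\theta_{j-1}$. For $j=2$ we have $\gamma=1$, whence $\log M_2\le Cq^{-a}\log^2(1/q)$. For $j\ge3$ we have $\log\theta_{j-1}\le\ell_{j-1}$, whence $\log M_j\le\ell_{j-1}^C$.

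Finally, let $j<d$ and repeat the proof of Lemma 3.4 with these tubes. Their $R_1$-neighbourhoods lie in $\hat F$, and the dilation uses only Corollary 3.5. The resulting scale is $(2\ell_{j-1}\theta_{j-1}M_j)^C\le\ell_j$. ∎

*Proof of Theorem 4.4(i).* Apply the proposition at the root, with $w=w_\emptyset$. Put $R=\ell_{d-1}^{C'}$ with $C'$ large, and $L=M_dR^C$. Except with probability $CL\exp(-(R/\ell_{d-1})^\gamma)$, the droplet $Q_R[L,L]$ is infected and then advances through $Q_R[L,2L]$.

Let $\Delta$ be the set of sites used. It consists of the tube $Q_R[0,2L]$, the $R_1$-neighbourhood of $Q_R[0,L]$, and the sets $\hat F$ for the front facets met during the final advance.

Choose an integer vector $u$ with $\langle u,w\rangle>0$ which is orthogonal to no vector of the frame. Then $\langle\cdot,u\rangle$ is maximal on the closed tube at a single vertex. Place the tube so that the origin is inside it and very close to this vertex. The sets $\hat F$ and the neighbourhood of $Q_R[0,L]$ lie at least $cR-C$ behind the vertex in direction $u$. Hence (2.1) holds.

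The diameter $n$ of $\Delta$ satisfies $\log n\le\ell_{d-1}^C$, with $C$ independent of $C'$. So for large $C'$ the origin is infected except with probability $(10n)^{-d}$. A union bound over the torus of side $3\lceil n\rceil$ gives $L_c\le3\lceil n\rceil$. Proposition 2.2, with $V=CR^{d-1}$, gives $\log T_{\rm rel}\le\ell_{d-1}^{C''}$. Since $d\ge3$, both bounds have the required form. ∎

### 5.2. Part II: the lower bound

Let $a\ge1$. By Definition 4.1 and compactness of the sphere, there is a finite tree $\mathcal F$ of flags, rooted at the empty flag, with the following properties.

* Every $f\in\mathcal F$ has $\alpha(f)\ge a$.
* If $|f|\le d-2$, the children of $f$ are the flags $(f,u)$, $u\in\mathcal T_f$, where $\mathcal T_f$ meets every open hemisphere of $f^\perp$.

Thus $\mathcal T_f$ spans $f^\perp$, and some combination of its elements with strictly positive coefficients vanishes. For a leaf $f\in\mathcal F$, no rule is contained in $W_f$, since otherwise $\alpha(f)=0$. The same then holds for every flag of $\mathcal F$. So all the sets $W_f$, $f\in\mathcal F$, are closed.

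#### 5.2.1. Fewer than $a$ sites

**Lemma 5.2.** *There is $R_0$ such that $[W_f\cup Z]\setminus W_f\subset B(Z,R_0)$ for every leaf $f\in\mathcal F$ and every $Z$ with $|Z|<a$.*

*Proof.* We first show that $Y=[W_f\cup Z]\setminus W_f$ is finite. We use the following observation.

**(O)** Let $(g,u)\in\mathcal F$ and let $\Gamma$ be a coset of $g^\perp$. Suppose that only finitely many infected sites lie above $\Gamma$ for $g$, and that $\langle\cdot,u\rangle$ is bounded above on the initially infected sites of $\Gamma$. Then it is bounded above on all infected sites of $\Gamma$.

Indeed, the first site of $\Gamma$ to be infected beyond a large level would use a rule contained in $W_{(g,u)}$.

Write $f=(u_1,\dots,u_{d-1})$ and $f_i=(u_1,\dots,u_i)$. Suppose that $Y\setminus f_i^\perp$ is finite, which is trivial for $i=0$. By (O), $Y\cap f_i^\perp$ meets finitely many cosets of $f_{i+1}^\perp$, and none of them is below $f_{i+1}^\perp$.

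If $i+1\le d-2$, each of these cosets other than $f_{i+1}^\perp$ contains finitely many sites of $Y$. Otherwise we could apply (O) to the highest exception, with every $u\in\mathcal T_{f_{i+1}}$, and find that its infected sites form a bounded set. Hence $Y\setminus f_{i+1}^\perp$ is finite.

By induction, $Y$ lies in finitely many lines parallel to $\mathbb L_f$. If $Y$ were infinite, one such line $y+\mathbb L_f$, with $y\notin W_f$, would contain infinitely many of its sites. As $W_f-y\subset W_f$, the set $Z-y$ would be a helping set, contradicting $\alpha(f)\ge a$.

Next, for a non-leaf $g\in\mathcal F$ we have $W_g=\bigcap_{u\in\mathcal T_g}W_{(g,u)}$. By downward induction, $[W_g\cup Z]\setminus W_g$ is therefore finite for all $g\in\mathcal F$ and $|Z|<a$.

Finally, suppose that $Z_n$ violates the lemma with $R_0=n$. Along a subsequence, $Z_n$ is a union of translates $y_{n,k}+Z^k$ of fixed sets, whose mutual distances diverge. Along a further subsequence, $W_f-y_{n,k}$ converges locally to a set $W^k$. This limit is $\mathbb Z^d$ or a translate of some $W_{f_i}$, so each $Y^k=[W^k\cup Z^k]\setminus W^k$ is finite. For large $n$, the set $W_f\cup\bigcup_k(y_{n,k}+Y^k)$ is closed and contains $Z_n$. This is a contradiction. ∎

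#### 5.2.2. Wedges

Put $R_2=10a(R_0+\varrho)$. A real vector $v\in\operatorname{span}f$ has *type* $f$ if $\operatorname{sgn}\langle x,v\rangle=\operatorname{sgn}_f(x)$ for all $x\in\mathbb Z^d$ with $|x|\le10R_2$.

We build a tree of vectors of depth $d$. Its root is $v_0=0$, and the children of the root form the set $\mathcal N(0)=\mathcal T_\emptyset$. A vector $v$ of depth $i\in\{1,\dots,d-1\}$ will have a type $f=(u_1,\dots,u_i)\in\mathcal F$. Its children are
$$\mathcal N(v)=\begin{cases}\{v+\varepsilon(u\pm u_k):u\in\mathcal T_f,\ k\le i\}&\text{if }i\le d-2,\\ \{v\pm\varepsilon u_k:k\le i\}&\text{if }i=d-1.\end{cases}$$
For small $\varepsilon$, these children have type $(f,u)$ in the first case and type $f$ in the second.

In all cases $v$ is a combination of $\mathcal N(v)$ with strictly positive coefficients. The set $\mathcal N(v)$ spans $\mathbb R^d$ if $v$ has depth at most $d-2$. At depth $d-1$ it spans the hyperplane $\operatorname{span}f$. Let $b=\max_v|\mathcal N(v)|$.

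Write $H_v(s)=\{x:\langle x,v\rangle<s\}$. An *$m$-wedge* is a set
$$H_{v_1}(s_1)\cup\dots\cup H_{v_k}(s_k),\qquad 0\le k\le m,$$
where $v_0,v_1,\dots,v_k$ is a path from the root. The empty set is a wedge.

The types along a path are initial segments of a single leaf $f$. So if $y$ is in the wedge, $x$ is not above $y$ for $f$, and $|x-y|\le10R_2$, then $x$ is in the wedge. This gives:

**(W)** *On the sites of a ball of diameter $10R_2$, a wedge is either everything or a translate of $W_f$, for some leaf $f\in\mathcal F$.*

In particular wedges are closed. From now on, *components* are formed by joining sites at distance at most $\varrho$.

**Definition 5.3.** A set $A$ is *$(m,n,D)$-inert* if, for every intersection $W$ of at most $n$ $m$-wedges, all components of $[W\cup A]\setminus W$ have diameter at most $D$.

Subsets of inert sets are inert. Given $A$, let $A_1$ be the set of $x\in A$ such that $|A\cap B(x,R_2)|\ge a$, and let $A_0=A\setminus A_1$.

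**Lemma 5.4.** *The set $A_0$ is $(d,n,2R_2)$-inert for every $n$.*

*Proof.* Join points of $A_0$ at distance at most $R_2/a$. Each resulting cluster $Z$ has fewer than $a$ points and diameter less than $R_2$. By (W) and Lemma 5.2, adding $Z$ to a wedge infects new sites only in $B(Z,R_0)$. These neighbourhoods are more than $2\varrho$ apart, so they do not interact.

Hence $[W\cup A_0]\setminus W\subset B(A_0,R_0)$ for every wedge $W$. This inclusion passes to intersections of wedges. ∎

The next lemma is a form of the Aizenman–Lebowitz argument [AL].

**Lemma 5.5.** *Let $D\ge2\varrho$ and $W,A\subset\mathbb Z^d$. Suppose that for every site $x$ there is a set $W_x$, equal to $W$ on $B_x=B(x,4D)$, such that all components of $[W_x\cup(A\cap B_x)]\setminus W_x$ have diameter at most $D$. Then the same bound holds for the components of $[W\cup A]\setminus W$.*

*Proof.* Starting from $W$, add sites one at a time, either from $A$ or by a rule. The first component outside $W$ with diameter larger than $D$ has diameter at most $2D+2\varrho$. It was generated from $W$ and $A$ inside its own $\varrho$-neighbourhood, which lies in some $B_x$. This contradicts the hypothesis. ∎

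#### 5.2.3. Burying defects

**Lemma 5.6.** *Let $v$ be a vector of the tree of depth at most $d-1$, and work in the span of $\mathcal N(v)$. Let $H=H_v(s)$, with $s=0$ and $H=\emptyset$ if $v=0$. Consider finitely many balls of radii at least $D$. Then there are polyhedra $P=\bigcap_{v'\in\mathcal N(v)}H_{v'}(t_{v'})$, each assigned its own non-empty set of balls, such that:*

1. *The sets $P\setminus H$ are more than $D$ apart. The diameter of $P\setminus H$ is at most $C$ times the sum of the radii of the balls assigned to $P$.*
2. *Each ball lies in $H$, or in some $P$, or is more than $D$ away from $H$ and from all the sets $P\setminus H$. The last case does not occur if $v=0$.*
3. *If all radii equal $D$, and any set of diameter $C'KD$ contains at most $K$ centres, with $C'$ a large constant, then each $P$ is assigned at most $K$ balls.*

*Proof.* Write $v=\sum\beta_{v'}v'$ with all $\beta_{v'}>0$, and put $h(P)=\sum\beta_{v'}t_{v'}-s$. For $x\in P\setminus H$ we have
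$$\sum_{v'}\beta_{v'}\big(t_{v'}-\langle x,v'\rangle\big)\le h(P),$$
and all terms are positive. Since $\mathcal N(v)$ spans the space, $\operatorname{diam}(P\setminus H)\le Ch(P)$.

Discard the balls contained in $H$, and perform the following operations for as long as possible.

* If an unassigned ball of radius $r'$ is within $D$ of $H$, or if $v=0$, enclose it in a new polyhedron with $h\le Cr'$.
* If an unassigned ball of radius $r'$ is within $D$ of some $P\setminus H$, absorb it in $P$ by raising every $t_{v'}$ by $Cr'$.
* If $x\in P\setminus H$ is within $D$ of $P'\setminus H$, merge $P$ and $P'$ into the polyhedron $P''$ with offsets $\max(t_{v'},t'_{v'})$.

In the last operation,
$$\max(t_{v'},t'_{v'})\le t_{v'}+t'_{v'}-\langle x,v'\rangle+D|v'|.$$
Since $\langle x,v\rangle\ge s$, this gives $h(P'')\le h(P)+h(P')+CD$. The procedure terminates, and items 1 and 2 follow.

For item 3, the first polyhedron with more than $K$ balls would have at most $2K$. All of them meet $P\setminus H$, so their centres would lie in a set of diameter $CKD$. ∎

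**Lemma 5.7.** *Let $W=H_1\cup\dots\cup H_m$ be a wedge along the path $v_1,\dots,v_m$, with $m\le d-2$, and put $H_0=\emptyset$. Let $E$ be a set of $N$ points and let $D\ge1$. Then there are at most $N$ sets, called caps, with the following properties.*

* *The caps are more than $D$ apart and have total diameter at most $CND$.*
* *The union $W^*$ of $W$ and the caps contains $B(E,D)$.*
* *Each cap has the form $P\setminus H_i$, where $0\le i\le m$ and $P$ has normals $\mathcal N(v_i)$. It is more than $D$ away from $H_{i+1},\dots,H_m$.*

*Consequently, on any ball of diameter $D$, the set $W^*$ equals either $W$ or some $H_1\cup\dots\cup H_i\cup P$. The latter is an intersection of at most $b$ $(i+1)$-wedges.*

*Proof.* Apply Lemma 5.6 with $v_0$ to the balls of radius $D$ around the points of $E$. This gives the first caps.

For $i=1,\dots,m$ in turn, enclose each current cap in a ball whose radius is $D$ plus the diameter of the cap. Apply Lemma 5.6 to these balls and to $H_i$. Add the new caps, and delete the old ones whose balls lie in $H_i$ or in a new polyhedron.

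The surviving old caps are more than $D$ away from $H_i$ and from the new caps. The number of caps does not increase. At each of the at most $d$ stages, the sum of the radii is multiplied by at most a constant. ∎

We will also use an elementary estimate.

**(C)** Suppose that $W\subset W^*$, and that $W^*\setminus W$ is covered by $N$ sets of total diameter $S$. Suppose also that the components of $[W^*\cup A]\setminus W^*$ have diameter at most $D$, where $D\ge\varrho$. Then the components of $[W\cup A]\setminus W$ have diameter at most $S+5(N+1)D$.

Indeed, such a component either avoids $W^*$, or lies within $D+\varrho$ of the covering sets.

**Corollary 5.8.** *Let $m\le d-2$ and $D\ge2\varrho$, and let $E$ be a set of $N$ points. Suppose that for every site $x$, either $B(x,4D)\subset B(E,13D)$, or $(A\setminus E)\cap B(x,4D)$ is $(m+1,bn,D)$-inert. Then $A$ is $(m,n,C_n(N+1)D)$-inert.*

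*Proof.* Let $W$ be an intersection of at most $n$ $m$-wedges. Apply Lemma 5.7, with $13D$ in place of $D$, to each of them, and intersect the results. This gives $W^*\supset W\cup B(E,13D)$.

On each ball $B(x,4D)$, the set $W^*$ is an intersection of at most $bn$ $(m+1)$-wedges. So Lemma 5.5 applies to $W^*$, and (C) concludes the proof. ∎

#### 5.2.4. The first scale

Applying Corollary 5.8 with $E=A_1$ would only work up to the scale $q^{-a/(d-1)}$, beyond which a ball contains too many points of $A_1$. To reach the scale $q^{-a}$ we use the fact that a half-space of leaf type can be bent in all directions but one. It can therefore be steered around the points of $A_1$, as long as most lines in that one direction avoid them.

Let $K=\lceil(ad+1)\log(1/q)\rceil$. With large constants $C_1$ and then $C_2$, put
$$s_1=C_1K,\qquad s_2=10s_1,\qquad s_3=C_2Ks_2,\qquad\lambda=q^{-a}s_3^{-(d-1)},\qquad\kappa=q^{-a}\log^{-2d}(1/q).$$

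**Proposition 5.9.** *Except with probability $e^{-c\kappa}$, the set of initially infected sites in $B(0,4\lambda)$ is $(d-2,b^{d-2},\lambda)$-inert.*

*Proof.* Let $A$ denote this set. Call $x\in A_1$ *crowded* if, for some leaf $f\in\mathcal F$, more than $K$ points of $A_1$ lie within $s_3$ of the line $x+f^\perp$. Let $A_3$ be the set of crowded points and $A_2=A_1\setminus A_3$.

*Step 1: there are few crowded points.* Fix a leaf $f$ and tile $\operatorname{span}f$ by cubes $T$ of side $s_3$. Let $N_T$ count the points of $A_1$ whose projection is within $s_3$ of $T$. Then $N_T$ is a sum of at most $Cq^{-a}$ indicators, each of mean at most $Cq^a$, with a bounded range of dependence.

Splitting these into boundedly many independent families and using Hölder's inequality gives $\mathbb E e^{2N_T}\le C$. Hence
$$\mathbb E\big[e^{N_T}\mathbf 1_{N_T>K}\big]\le Ce^{-K}\le\lambda^{-d}.$$
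At most $C\lambda^{d-1}$ cubes are relevant, and they split into boundedly many families within which the $N_T$ are independent. For each family, $\mathbb E\exp\big(\sum_TN_T\mathbf 1_{N_T>K}\big)\le2$. Summing over families and leaves gives
$$\mathbb P(|A_3|\ge N)\le Ce^{-cN}.$$
Since $\lambda/s_3\ge c\kappa$, it remains to prove that $A$ is $(d-2,b^{d-2},C(|A_3|+1)s_3)$-inert.

*Step 2: bending the caps.* Let $W$ be an intersection of at most $b^{d-2}$ $(d-2)$-wedges. Apply Lemma 5.7 to each of them, with $E=A_3$ and $D=s_3$.

Consider a cap of the form $P\setminus H_{d-2}$. Each half-space $H=H_v(t_v)$ defining $P$ has a normal $v$ whose type is a leaf $f$. Project along the line $f^\perp$. Apply Lemma 5.6 in $\operatorname{span}f$, with $D=s_2$, to $H$ and the balls of radius $s_2$ around the projections of the points of $A_2$. Item 3 of that lemma applies, because these points are not crowded and $C_2$ is large.

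Let $\tilde H$ be the union of $H$ and the preimages of the resulting polyhedra. It has three properties.

* $H\subset\tilde H\subset H_v(t_v+CKs_2)$.
* On any ball of diameter $s_2$, it equals $H$ or an intersection of sets $H\cup H_{v'}(t)$ with $v'\in\mathcal N(v)$.
* For each $x\in A_2$, it either contains $B(x,s_2)$ or is disjoint from it.

Replace $P$ by the intersection $\tilde P$ of the sets $\tilde H$. Moving the offsets of a non-empty polyhedron with fixed normals by $t$ moves the polyhedron by at most $Ct$ [Hof]. So the new cap $\tilde P\setminus H_{d-2}$ lies within $CKs_2$ of the old one. For large $C_2$, the caps of a given wedge remain more than $2s_2$ apart.

Do this for all such caps. Then intersect the enlarged wedges to obtain a set $W^*\supset W\cup A_3$.

*Step 3: the remaining sites.* We check the hypothesis of Lemma 5.5 for $W^*$, with $D=s_1$. Let $B$ be a ball of radius $4s_1$.

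If $B\cap A_2=\emptyset$, then $A\cap B\subset A_0\cup W^*$. On $B$, the set $W^*$ is an intersection of $d$-wedges. So Lemma 5.4 applies.

If $B$ contains a point $x\in A_2$, then $B\subset B(x,s_2)$, so each $\tilde P$ contains $B$ or misses it. Hence, on $B$, the set $W^*$ is an intersection of at most $b^{d-1}$ $(d-2)$-wedges. Moreover $|A_2\cap B|\le K$. By Lemma 5.4 and Corollary 5.8, with $E=A_2\cap B$ and $D=2R_2$, the set $A_0\cup(A_2\cap B)$ is $(d-2,b^{d-1},CK)$-inert. This suffices if $C_1$ is large.

Thus the components of $[W^*\cup A]\setminus W^*$ have diameter at most $s_1$. The set $W^*\setminus W$ is covered by at most $C|A_3|$ caps of total diameter at most $C|A_3|s_3$. Now (C) concludes the proof. ∎

#### 5.2.5. The larger scales

Put $D_{d-2}=\lambda$ and $\pi_{d-2}=e^{-c\kappa}$. For $m=d-2,\dots,0$ put
$$D_{m-1}=\pi_m^{-1/(2d)},\qquad\pi_{m-1}=\exp\big(-\sqrt{D_{m-1}}\big).$$
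Then $\log_{(d-1)}D_{-1}\ge c\kappa$. For $0\le m\le d-2$, call a site $x$ *$m$-bad* if $A\cap B(x,4D_m)$ is not $(m,b^m,D_m)$-inert.

We claim that a site is $m$-bad with probability at most $\pi_m$. For $m=d-2$ this is Proposition 5.9. Assume it for some $m\ge1$, and let $E$ be a maximal $9D_m$-separated set of $m$-bad sites in $B(0,5D_{m-1})$. The balls defining badness of these sites are disjoint, so
$$\mathbb P(|E|\ge N)\le(CD_{m-1}^d\pi_m)^N\le e^{-N}.$$
By Corollary 5.8, $A\cap B(0,4D_{m-1})$ is $(m-1,b^{m-1},C(|E|+1)D_m)$-inert. Taking $N=\lceil\sqrt{D_{m-1}}\rceil$ proves the claim for $m-1$.

We need one more scale at the bottom. Put $D_{d-1}=q^{-1/(2d)}$, and call $x$ *$(d-1)$-bad* if $A\cap B(x,4D_{d-1})$ is not $(0,1,D_{d-1})$-inert. By Corollary 5.8, taking for $E$ the infected sites of the ball, this requires more than $2ad+2$ such sites. So it has probability $o(\lambda^{-d})$.

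*Proof of Theorem 4.4(ii).* With probability tending to one, two things hold. First, for each $0\le m\le d-1$ there is no $m$-bad site in $B(0,10D_{m-1})$. Second, $A\cap B(0,D_{d-1})=\emptyset$.

On this event, Lemma 5.5 with $W=\emptyset$ shows that the components of $[A\cap B(0,D_{m-1})]$ have diameter at most $D_m$. So if the origin belongs to that closure, it belongs to $[A\cap B(0,D_m)]$. Iterating from $m=0$ to $m=d-1$ shows that $0\notin[A\cap B(0,D_{-1})]$. Hence $T_c\ge\lfloor D_{-1}/\varrho\rfloor$.

Now consider a torus of side $n\le D_{-1}$. If $n\le9D_{d-1}$, then with high probability it contains no infected site. Otherwise $9D_m<n\le9D_{m-1}$ for some $m$. With high probability, uniformly in $n$, the periodic extension of the configuration then has no $m$-bad site. By Lemma 5.5 its closure has bounded components, so the torus is not fully infected. Hence $L_c>D_{-1}$. ∎

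## Appendix A. Computability of the difficulty

Since $\alpha(\mathcal U)$ is finite, it suffices to give finite, checkable certificates for the statements $\alpha(\mathcal U)\le a$ and $\alpha(\mathcal U)\ge a$. One then enumerates certificates until two of them match.

*The inequality $\alpha(f)\le a$.* For a leaf, a certificate consists of $Z$, $S$ and $e$ with $|Z|\le a$, together with finite derivations of the inclusions in Lemma 4.2. These imply that $Z$ is a helping set.

For a shorter flag, a certificate consists of a frame, an integer vector $w$ such that $\mathcal U_f$ is $w$-soft, and certificates for the finitely many one-dimensional cells with $\langle u,w\rangle>0$. Softness is decided by inspecting the cells. All other directions in the hemisphere have difficulty zero, by Lemma 4.3(a). Lemmas 4.2 and 4.3(c) show that a certificate exists whenever $\alpha(f)\le a$.

*The inequality $\alpha(\mathcal U)\ge a$, for $a\ge1$.* A certificate consists of a finite tree $\mathcal F$ whose sets $\mathcal T_f$ meet every open hemisphere of $f^\perp$, together with an integer $R_0$. With $R_2$ as in Section 5.2.2, one checks the following for each leaf $f$.

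Let $W$ be the trace on $B(0,4R_2)$ of a translate of $W_f$. These traces are initial segments of the order defined by $f$, so they can be listed. Let $Z\subset B(0,R_2)$ with $|Z|<a$. Then the process restricted to $B(0,4R_2)$ and started from $W\cup Z$ must infect no new site outside $B(Z,R_0)$.

Splitting an arbitrary $Z$ into clusters, as in Lemma 5.4, shows that such a leaf has no helping set of size less than $a$. Definition 4.1 then gives $\alpha(\mathcal U)\ge a$. Conversely, Lemma 5.2 provides a certificate whenever $\alpha(\mathcal U)\ge a$. ∎

## References

[AL] M. Aizenman and J. L. Lebowitz, *Metastability effects in bootstrap percolation*, J. Phys. A 21 (1988).

[AD] D. Aldous and P. Diaconis, *The asymmetric one-dimensional constrained Ising model: rigorous results*, J. Stat. Phys. 107 (2002).

[BBMS1] P. Balister, B. Bollobás, R. Morris and P. Smith, *The critical length for growing a droplet*, arXiv:2203.13808.

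[BBMS2] P. Balister, B. Bollobás, R. Morris and P. Smith, *Universality for monotone cellular automata*, arXiv:2203.13806.

[BBMS3] P. Balister, B. Bollobás, R. Morris and P. Smith, *Uncomputability of critical probabilities for monotone cellular automata*.

[BBPS] P. Balister, B. Bollobás, M. Przykucki and P. Smith, *Subcritical $\mathcal U$-bootstrap percolation models have non-trivial phase transitions*, Trans. Amer. Math. Soc. 368 (2016).

[BBDM] J. Balogh, B. Bollobás, H. Duminil-Copin and R. Morris, *The sharp threshold for bootstrap percolation in all dimensions*, Trans. Amer. Math. Soc. 364 (2012).

[Ben] C. H. Bennett, *Time/space trade-offs for reversible computation*, SIAM J. Comput. 18 (1989).

[BDMS] B. Bollobás, H. Duminil-Copin, R. Morris and P. Smith, *Universality for two-dimensional critical cellular automata*, Proc. Lond. Math. Soc. 126 (2023).

[BSU] B. Bollobás, P. Smith and A. Uzzell, *Monotone cellular automata in a random environment*, Combin. Probab. Comput. 24 (2015).

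[CC] R. Cerf and E. N. M. Cirillo, *Finite size scaling in three-dimensional bootstrap percolation*, Ann. Probab. 27 (1999).

[CM] R. Cerf and F. Manzo, *The threshold regime of finite volume bootstrap percolation*, Stochastic Process. Appl. 101 (2002).

[vEF] A. C. D. van Enter and A. Fey, *Metastability thresholds for anisotropic bootstrap percolation in three dimensions*, J. Stat. Phys. 147 (2012).

[Har] I. Hartarsky, *Bisection for kinetically constrained models revisited*, Electron. Commun. Probab. 26 (2021).

[HMT1] I. Hartarsky, L. Marêché and C. Toninelli, *Universality for critical KCM: infinite number of stable directions*, Probab. Theory Related Fields 178 (2020).

[HMT2] I. Hartarsky, F. Martinelli and C. Toninelli, *Universality for critical KCM: finite number of stable directions*, Ann. Probab. 49 (2021).

[Hof] A. J. Hoffman, *On approximate solutions of systems of linear inequalities*, J. Res. Nat. Bur. Standards 49 (1952).

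[MMT] F. Martinelli, R. Morris and C. Toninelli, *Universality results for kinetically constrained spin models in two dimensions*, Comm. Math. Phys. 369 (2019).

[MT] F. Martinelli and C. Toninelli, *Towards a universality picture for the relaxation to equilibrium of kinetically constrained models*, Ann. Probab. 47 (2019).

[Sch] R. H. Schonmann, *On the behavior of some cellular automata related to bootstrap percolation*, Ann. Probab. 20 (1992).
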